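\documentclass[11pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\rea}{\mathbb{R}}
\newcommand{\BBZ}{\mathbb{Z}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\teta}{\tilde{\eta}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Weak type $L\log\log L$ bounds for Radon transforms along curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adapting a method from \cite{oberlin}, we prove that the Hilbert transform and the maximal function along any finite-type curve in $\rea^d$ are of weak type $L\log\log L$. We also give a finite-type surface in $\rea^3$ for which the older $L\log L$ bound is best possible.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a real $d\times d$ matrix with $|Ax|\ge 2^a|x|$ for some $a>0$ (any matrix with eigenvalues outside the closed unit disc has this property in suitable coordinates). Let $\{\nu_j\}_{j\in\BBZ}$ be complex measures on the unit ball with uniformly bounded total variation, and let $\mu_j$ be the dilate
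\[
\int f\,d\mu_j=\int f(A^jx)\,d\nu_j(x).
\]
We study the maximal operator
\[
T^*[f]:=\sup_j|\mu_j*f|
\]
and the maximally truncated singular Radon transform
\[
T^\sharp[f]:=\sup_{J\le J'}\Big|\sum_{J\le j\le J'}\mu_j*f\Big|.
\]
Whenever $T^\sharp$ is mentioned, we assume that $\nu_j(\rea^d)=0$ for all $j$. The model cases are the maximal function and the Hilbert transform along a curve $\gamma$,
\[
M_\gamma[f](x):=\sup_{0<r\le1}\frac1{2r}\int_{-r}^r|f(x-\gamma(t))|\,dt,\qquad
H^\sharp_\gamma[f](x):=\sup_{0<r<R\le 1}\Big|\int_{r<|t|<R}f(x-\gamma(t))\frac{dt}{t}\Big|.
\]
For finite-type curves these are bounded on $L^p$, $1<p<\infty$; see \cite{steinwainger}, \cite{DR}. Our concern is their behavior near $L^1$. An operator $S$ is of \emph{weak type $L\log\log L$} if
\begin{equation}\label{weak}
|\{|S[f]|>\lambda\}|\le C\int\frac{|f|}{\lambda}\,\Phi\Big(\frac{|f|}{\lambda}\Big)\,dx,\qquad\lambda>0,
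\end{equation}
with $\Phi(t)=\log\log(e^e+t)$. It is of \emph{weak type $L\log L$} if this holds with $\Phi(t)=\log(e+t)$.

Christ and Stein \cite{CS} showed that the Hilbert transform along $(t,t^2,\dots,t^d)$ maps $L\log L$ locally to weak $L^1$. For hypersurfaces, the following improvement was obtained in \cite{STW} (see also \cite{christ}, \cite{CK}).

\begin{theorem}[Seeger, Tao, Wright]\label{stw}
Let $A=2^P$, where the eigenvalues of $P$ have positive real parts. Let every $\nu_j$ be the same smooth density on a compact piece of a hypersurface whose Gaussian curvature does not vanish to infinite order at any point. Then $T^*$ is of weak type $L\log\log L$, and so is $f\mapsto\sum_j\mu_j*f$ if the density has mean zero.
\end{theorem}

This covers the parabola. The proof rests on pointwise bounds for the convolution of the measure with its reflection. For a curve in $\rea^d$, $d\ge3$, that convolution is a singular measure, and as far as we know the Christ--Stein bound has remained the best available, even for $(t,t^2,t^3)$. One may therefore ask whether Theorem \ref{stw} extends to curves, and more generally to all submanifolds of finite type. We show that the answer is yes to the first question and no to the second.

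Say that a smooth curve $\gamma$ is of \emph{finite type at $t$} if $\gamma'(t),\gamma''(t),\dots$ span $\rea^d$, and write $\gamma[\chi]$ for the image of $\chi(t)\,dt$ under $\gamma$.

\begin{theorem}\label{curves}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] If $\gamma:[-1,1]\to\rea^d$ is smooth, $\gamma(0)=0$, and $\gamma$ is of finite type at $0$, then $M_\gamma$ and $H_\gamma^\sharp$ are of weak type $L\log\log L$. For polynomial $\gamma$ the restrictions $r,R\le1$ may be removed.
\item[(b)] Let $\nu_j=\epsilon_j\gamma[\chi]$, where $|\epsilon_j|\le1$, $\chi\in C_c^\infty$, and $\gamma$ is of finite type at each point of $\supp\chi$. Then $T^*$ and $T^\sharp$ are of weak type $L\log\log L$, for every $A$.
\end{enumerate}
\end{theorem}

By the usual density argument, for $\gamma$ as in (a) and $f$ locally in $L\log\log L$, the averages of $f$ over $x-\gamma([-r,r])$ tend to $f(x)$ almost everywhere as $r\to0$, and the principal value Hilbert transform along $\gamma$ exists almost everywhere.

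We deduce Theorem \ref{curves} from a criterion which makes no reference to smoothness. Here $L^p_\alpha$ is the Bessel potential space.

\begin{theorem}\label{criterion}
Let $0<s\le d$ and $1<p\le2$. Assume that, uniformly in $j$,
\begin{gather}
\text{$\supp\nu_j$ can be covered by $O(r^{-s})$ balls of radius $r$, for $0<r\le1$,}\label{dimension}\\
\|\nu_j*f\|_{L^p_{s/p'}}\lesssim\|f\|_{L^p}.\label{smoothing}
\end{gather}
Then $T^*$ and $T^\sharp$ are of weak type $L\log\log L$.
\end{theorem}

Finite type alone is not enough once the dimension of the submanifold exceeds one.

\begin{theorem}\label{cylinder}
Let $d=3$ and $A=\diag(2,2,8)$. Let every $\nu_j$ be the image of $\chi(u,t)\,du\,dt$ under $(u,t)\mapsto(u,t,u+t^2)$, where $0\le\chi\in C_c^\infty$ and $\chi\ge1$ on $[1,2]\times[-1,1]$.\footnote{Scalar dilations commute with $A$, so the unit ball may be replaced by any fixed ball, here and elsewhere.} Then $T^*$ is of weak type $L\log L$. If it satisfies \eqref{weak} with a nondecreasing $\Phi$, then $\Phi(t)\gtrsim\log t$ for large $t$.
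\end{theorem}

The plan of the proof of Theorem \ref{criterion} comes from Oberlin's work \cite{oberlin} on sparse bounds. He splits the functions by height and compares the height with the frequency of the measure. On the intermediate scales, where neither cancellation nor $L^2$ decay is of use, he replaces the trivial $L^1$ estimate by an $L^p$-improving one. We do the same, with the smoothing estimate \eqref{smoothing} in that role.

Several other ingredients are borrowed. The stopping time and its exceptional set go back to Christ \cite{christ}. The use of a short window of scales around the stopping time, and the restoration of cancellation after stopping, are from \cite{STW}. The pairing of \eqref{dimension} with an $L^p$ regularity hypothesis is due to Seeger and Wright \cite{SW}, who obtained $H^1\to L^{1,\infty}$ bounds from it for isotropic dilations. For curves, \eqref{smoothing} is a deep theorem of Ko, Lee and Oh \cite{KLO}, following \cite{PS} and \cite{BGHS} in dimensions three and four.

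We make no claim about the optimality of the double logarithm in Theorem \ref{curves}. The example in Theorem \ref{cylinder} depends on the fact that $A$ moves the axis of the cylinder. It therefore leaves room for an $L\log\log L$ bound for all real-analytic submanifolds of finite type when $A$ is scalar, which we do not know how to prove.

\section{A review of the $L\log L$ theory}\label{review}

This section fixes notation, proves two orthogonality lemmas in the style of \cite{DR}, and recalls where the logarithm of Christ and Stein comes from. By monotone convergence we may assume throughout that $j$ runs over a finite interval $[N_1,N_2]$. No constant will depend on this interval.

Let $\Delta=|\det A|$, and let $B(r)$ be the open ball of radius $r$ about the origin. The ellipsoids $A^\ell B(1)$ increase with $\ell$, so their translates obey the Vitali covering lemma. The associated maximal operator $\calM$ is thus of weak type $(1,1)$ and bounded on $L^p$, $p>1$.

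Fix a real even Schwartz function $\phi$ with $\hat\phi=1$ on $B(1)$ and $\hat\phi=0$ outside $B(2)$. Put
\[
\phi_{j,k}(x):=\Delta^{-j}2^{kd}\phi(2^kA^{-j}x),\qquad\eta_{j,k}:=\phi_{j,k}-\phi_{j,k-1},\qquad\teta_{j,k}:=\eta_{j,k-1}+\eta_{j,k}+\eta_{j,k+1}.
\]
Then $\eta_{j,k}=\eta_{j,k}*\teta_{j,k}$. After a change of variables, \eqref{smoothing} gives
\begin{equation}\label{piece}
\|\mu_j*\teta_{j,k}*h\|_{L^p}\lesssim2^{-ks/p'}\|\teta_{j,k}*h\|_{L^p},\qquad k\ge0.
\end{equation}
Since $L^p$ multipliers are bounded functions, it also gives $|\hat\nu_j(\xi)|\lesssim|\xi|^{-s/p'}$. For a sequence of functions we write
\[
[h_j]:=\sup_{J\le J'}\Big|\sum_{J\le j\le J'}h_j\Big|,\qquad\text{so that}\qquad\sup_j|h_j|\le[h_j]\le\sum_j|h_j|.
\]

\begin{lemma}\label{orth}
For $1<p\le2$, and uniformly in $k\in\BBZ$,
\[
\big\|[\eta_{j,k}*h_j]\big\|_{L^p}\lesssim\Big(\sum_j\|h_j\|_{L^p}^p\Big)^{1/p}.
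\]
\end{lemma}

\begin{proof}
A scalar dilation reduces matters to $k=0$. The Fourier transform of $\eta_{j,0}$ is supported where $\frac12\le|(A^*)^j\xi|\le2$, and these sets have bounded overlap because $|A^*\xi|\ge2^a|\xi|$. Hence $H:=\sum_j\eta_{j,0}*h_j$ obeys the asserted bound for $p=2$. It does so trivially for $p=1$, and so for $1\le p\le2$ by interpolation.

The multiplier of $\phi_{J,1}$ equals $1$ on the $j$th set if $j\ge J$, and vanishes there if $j\le J-3/a$. Therefore
\[
\Big|\sum_{j\ge J}\eta_{j,0}*h_j\Big|\lesssim\calM[H]+\sup_j\calM[\eta_{j,0}*h_j].
\]
Bound the supremum by an $\ell^p$ sum and take $L^p$ norms.
\end{proof}

We will need the $L^2$ estimate for a good function which varies with the scale.

\begin{lemma}\label{good}
Assume \eqref{smoothing}, and suppose that $|u_{N_1}|+\sum_{N_1<j\le N_2}|u_j-u_{j-1}|\le U$ pointwise. Then $\|\sup_j|\mu_j*u_j|\|_{L^2}\lesssim\|U\|_{L^2}$. If the $\nu_j$ have mean zero, then also $\|[\mu_j*u_j]\|_{L^2}\lesssim\|U\|_{L^2}$.
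\end{lemma}

\begin{proof}
In the mean zero case $|\hat\nu_j(\xi)|\lesssim\min(|\xi|,|\xi|^{-s/p'})$. Expand
\[
\mu_j*u_j=\sum_{k\in\BBZ}\eta_{j,k}*(\mu_j*\teta_{j,k}*u_j).
\]
By Lemma \ref{orth} and Plancherel's theorem, for some $c>0$,
\[
\|[\mu_j*u_j]\|_{L^2}\lesssim\sum_k2^{-c|k|}\Big(\sum_j\|\teta_{j,k}*u_j\|_{L^2}^2\Big)^{1/2}.
\]
Each square sum on the right is $\lesssim\|U\|_{L^2}$ by duality. Indeed, summation by parts and Lemma \ref{orth} give
\[
\Big|\sum_j\int(\teta_{j,k}*u_j)\,h_j\Big|=\Big|\int\sum_ju_j\,(\teta_{j,k}*h_j)\Big|\le\int U\,[\teta_{j,k}*h_j]\lesssim\|U\|_{L^2}\Big(\sum_j\|h_j\|_{L^2}^2\Big)^{1/2}.
\]
Only the bound on $\hat\nu_j$ was used, so in the general case the argument applies to $\nu_j-\nu_j(\rea^d)\phi$. What remains is controlled by $\sup_j|\phi_{j,0}*u_j|\lesssim\calM[U]$.
\end{proof}

Now consider a Calder\'on--Zygmund bad function of height $2^m$, supported on an ellipsoid of scale $\ell$, and convolve it with $\mu_{\ell+t}*\eta_{\ell+t,k}$. Cancellation disposes of $k\le at/2$, and Fourier decay disposes of $k\gg m$. About $m$ values of $t$ are left. Estimating each of them in $L^1$ costs a factor $m$, which is the $L\log L$ bound. We will reduce the number of scales treated in this way to $O(\log(m+1))$.

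\section{Proof of Theorem \ref{criterion}}\label{main}

The following stopping time separates the scales at which a function is spread out from those at which its convolution with $\mu_j$ has small support.

\begin{lemma}\label{stop}
Assume \eqref{dimension}. Let $h\ge0$ be bounded and integrable, let $L\ge1$ be an integer, and put $\varepsilon=2^{-asL/2}$. There are a measurable function $\kappa:\rea^d\to\BBZ\cup\{-\infty\}$ and a set $X$ with $|X|\lesssim\|h\|_{L^1}$ such that, for $N_1\le j\le N_2$,
\begin{gather}
\int_{x+A^jB(2^{-k})}h\,1_{\{\kappa<j\}}\le\varepsilon\,\Delta^j2^{-k(d-s)}\qquad\text{for all $x$ and all integers $k\ge aL/2$},\label{spread}\\
y+\supp\mu_j\subset X\qquad\text{whenever }j\le\kappa(y)-L.\label{tendril}
\end{gather}
\end{lemma}

\begin{proof}
Proceed through $j=N_2,N_2-1,\dots,N_1$. At stage $j$, look for an ellipsoid $R=x+A^jB(2^{-k})$, with $k\ge aL/2$, such that the integral of $h$ over the points of $R$ where $\kappa$ is not yet defined exceeds $\varepsilon\Delta^j2^{-k(d-s)}$. If there is one, select it, set $\kappa=j$ on those points, and look again.

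Since $h$ is bounded, only finitely many $k$ can occur. Each selection therefore uses a definite amount of $\|h\|_{L^1}$, and the stage terminates. At that moment the undefined points are those which will have $\kappa<j$, so \eqref{spread} holds. After the last stage, set $\kappa=-\infty$ on the remaining points. Different selections use disjoint sets, so
\begin{equation}\label{packing}
\sum_{R\text{ selected}}\varepsilon\,\Delta^{j(R)}2^{-k(R)(d-s)}\le\|h\|_{L^1}.
\end{equation}

For $R$ selected with parameters $(j,k)$, let
\[
X_R:=\bigcup_{i\ge L}\big(R+\supp\mu_{j-i}\big),
\]
and let $X$ be the union of the $X_R$. Then \eqref{tendril} holds. To estimate $|X_R|$, observe that
\[
A^{j-i}B(2^{ai-k})\subset A^jB(2^{-k}).
\]
If $ai\le k$, cover $\supp\nu_{j-i}$ by $O(2^{s(k-ai)})$ balls of radius $2^{ai-k}$. This covers $R+\supp\mu_{j-i}$ by the same number of translates of the concentric double $2R$. All the sets with $ai>k$ lie in $2R$ itself. Summing over $i\ge L$,
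\[
|X_R|\lesssim\Delta^j2^{-kd}\big(2^{s(k-aL)}+1\big)\lesssim\varepsilon\,\Delta^j2^{-k(d-s)},
\]
where we used $2^{-ks}\le\varepsilon$. Now apply \eqref{packing}.
\end{proof}

We turn to \eqref{weak}, taking $\lambda=1$. With finitely many scales the operators are continuous on $L^1$, so we may assume that $f$ is bounded and integrable. As in \cite{oberlin}, split $f$ by height:
\[
f^0:=f\,1_{\{|f|\le1\}},\qquad f^m:=f\,1_{\{2^{m-1}<|f|\le2^m\}},\quad m\ge1.
\]
It suffices to bound the measure of the level set by a constant times
\begin{equation}\label{goal}
\|f\|_{L^1}+\sum_{m\ge1}\log(m+1)\,\|f^m\|_{L^1}.
\end{equation}

For almost every $x$ with $|f(x)|>1$ there is a largest $\ell$ for which the average of $|f|$ over $x+A^\ell B(1)$ exceeds $1$. The Vitali lemma selects disjoint ellipsoids $Q=x_Q+A^{\ell(Q)}B(1)$ from these, whose concentric triples cover almost all of $\{|f|>1\}$. We have
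\[
\sum_Q|Q|\le\|f\|_{L^1},\qquad\int_{3Q}|f|\lesssim|Q|,
\]
the second bound by the maximality of $\ell(Q)$. Partition $\{|f|>1\}$, up to a null set, into sets $S_Q\subset3Q$, and write $f^m_Q:=f^m1_{S_Q}$.

For $m\ge1$ let $L_m$ be the least positive integer such that
\[
\varepsilon_m:=2^{-asL_m/2}\le(m+1)^{-4p'}.
\]
Thus $L_m\lesssim\log(m+1)$. Let $\kappa_m$ and $X_m$ be given by Lemma \ref{stop} for $h=|f^m|$ and $L=L_m$. The exceptional set
\[
E:=\bigcup_Q4Q\ \cup\ \bigcup_mX_m
\]
has $|E|\lesssim\|f\|_{L^1}$. On the support of $f^m_Q$ define $\tau:=\max(\kappa_m,\ell(Q))$. For each $j$, decompose
\begin{equation}\label{split}
f=f^0+\sum_{m,Q}f^m_Q1_{\{j\le\tau-L_m\}}+\sum_{m,Q}f^m_Q1_{\{\tau-L_m<j\le\tau+L_m\}}+\sum_{m,Q}f^m_Q1_{\{j>\tau+L_m\}}.
\end{equation}

The convolution of $\mu_j$ with the first sum vanishes outside $E$. This follows from \eqref{tendril} at points where $\tau=\kappa_m$, and from $3Q+\supp\mu_j\subset4Q$ at points where $\tau=\ell(Q)$.

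A point in the support of $f^m$ contributes to the second sum for at most $2L_m$ values of $j$. The convolutions with that sum therefore have total $L^1$ norm
\[
\lesssim\sum_mL_m\|f^m\|_{L^1},
\]
which is acceptable for \eqref{goal}. This is the only place where the double logarithm is lost.

The terms of the third sum have no cancellation, so we restore it. Put
\[
f^m_{Q,j}:=f^m_Q1_{\{j>\tau+L_m\}},\qquad u^m_{Q,j}:=\frac{1_Q}{|Q|}\int f^m_{Q,j},\qquad b^m_{Q,j}:=f^m_{Q,j}-u^m_{Q,j}.
\]
The sets $\{j>\tau+L_m\}$ increase with $j$. Hence the functions $u_j:=f^0+\sum_{m,Q}u^m_{Q,j}$ satisfy the hypothesis of Lemma \ref{good} with
\[
U:=|f^0|+\sum_Q\frac{1_Q}{|Q|}\int_{S_Q}|f|.
\]
Since $U\lesssim1$ and $\|U\|_{L^1}\le\|f\|_{L^1}$, that lemma and Chebyshev's inequality bound their contribution by $\|f\|_{L^1}$.

For both operators, it remains to prove that
\begin{equation}\label{bad}
\Big|\Big\{\Big[\mu_j*\sum_{m,Q}b^m_{Q,j}\Big]>\tfrac13\Big\}\Big|\lesssim\|f\|_{L^1}.
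\end{equation}
The function $b^m_{Q,j}$ has mean zero, is supported in $3Q$, and has $L^1$ norm at most $2\|f^m_Q\|_{L^1}$. It vanishes unless $t:=j-\ell(Q)>L_m$. With $K=\lfloor at/2\rfloor$, write
\begin{equation}\label{lowhigh}
b^m_{Q,j}=\phi_{j,K}*b^m_{Q,j}+\sum_{k>at/2}\eta_{j,k}*b^m_{Q,j}.
\end{equation}
For $y\in3Q$ we have $|A^{-j}(y-x_Q)|\le3\cdot2^{-at}$. Cancellation then gives
\[
\|\mu_j*\phi_{j,K}*b^m_{Q,j}\|_{L^1}\lesssim2^{K-at}\|f^m_Q\|_{L^1}\le2^{-at/2}\|f^m_Q\|_{L^1},
\]
and the sum of this over $j$, $m$ and $Q$ is $\lesssim\|f\|_{L^1}$.

The high frequency terms of \eqref{lowhigh} add up to
\[
\sum_m\ \sum_{k>aL_m/2}\eta_{j,k}*b_j^{m,k},\qquad\text{where}\qquad b_j^{m,k}:=\sum_{Q:\ L_m<j-\ell(Q)<2k/a}b^m_{Q,j}.
\]
Fix $m$ and $k>aL_m/2$. Each $Q$ occurs for $O(k)$ values of $j$, so
\begin{equation}\label{lone}
\sum_j\|b_j^{m,k}\|_{L^1}\lesssim k\,\|f^m\|_{L^1}.
\end{equation}
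We also have the pointwise bound $|b_j^{m,k}|\le|f^m|1_{\{\kappa_m<j\}}+U$. The kernel $|\teta_{j,k}|$ is dominated by $\Delta^{-j}2^{kd}$ times a summable combination of indicators of translates of $A^jB(2^{-k})$. Using \eqref{spread}, together with $|f^m|\le2^m$ and $U\lesssim1\le\varepsilon_m2^{ks}$, we obtain
\begin{equation}\label{linfty}
\|\teta_{j,k}*b_j^{m,k}\|_{L^\infty}\lesssim\min(\varepsilon_m2^{ks},2^m).
\end{equation}
The factor $2^{ks}$ is exactly what the smoothing estimate can absorb. By \eqref{piece} and \eqref{linfty},
\begin{align*}
\|\mu_j*\teta_{j,k}*b_j^{m,k}\|_{L^p}^p&\lesssim2^{-ks(p-1)}\|\teta_{j,k}*b_j^{m,k}\|_{L^\infty}^{p-1}\|b_j^{m,k}\|_{L^1}\\
&\lesssim\min(\varepsilon_m,2^{m-ks})^{p-1}\|b_j^{m,k}\|_{L^1}.
\end{align*}
Lemma \ref{orth} and \eqref{lone} now give
\begin{equation}\label{mk}
\big\|[\mu_j*\eta_{j,k}*b_j^{m,k}]\big\|_{L^p}\lesssim k\,\min(\varepsilon_m,2^{m-ks})^{1/p'}\|f\|_{L^1}^{1/p}.
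\end{equation}
The two entries of the minimum agree at $k=m/s+aL_m/2\lesssim m$, and the second decays geometrically from there on. The sum of \eqref{mk} over $k$ is therefore
\[
\lesssim m^2\varepsilon_m^{1/p'}\|f\|_{L^1}^{1/p}\le(m+1)^{-2}\|f\|_{L^1}^{1/p}.
\]
Summing over $m$ and applying Chebyshev's inequality yields \eqref{bad}. This proves Theorem \ref{criterion}.

For later use, note what the argument gives without \eqref{dimension}. Take $\kappa_m=-\infty$, $X_m=\emptyset$ and $L_m=\lceil4m/(as)\rceil$. Then \eqref{mk} holds with $2^{m-ks}$ in place of the minimum. This quantity is at most $2^{-ks/2}$ for $k>aL_m/2$, so the sum over $m$ and $k$ converges, and we recover the weak type $L\log L$ bound.

\section{Proof of Theorem \ref{curves}}

Condition \eqref{dimension} holds for curves with $s=1$, so the issue is \eqref{smoothing}. Write $\|\nu\|_*$ for the norm of $f\mapsto\nu*f$ from $L^p$ to $L^p_{1/p'}$. We use the following result.

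\begin{theorem}[Ko, Lee, Oh {\cite[Theorem 1.1]{KLO}}]\label{klo}
Let $\gamma$ be a smooth curve in $\rea^d$, $d\ge2$, with $\det(\gamma',\dots,\gamma^{(d)})\ne0$ on a compact interval, and let $\chi$ be smooth and supported in the interior of that interval. Then convolution with $\gamma[\chi]$ maps $L^q$ to $L^q_{1/q}$ for $2(d-1)<q<\infty$.
\end{theorem}

A multiplier has the same norm on $L^p$ and $L^{p'}$, so this says that $\|\gamma[\chi]\|_*<\infty$ when $p'>2(d-1)$. We need this bound uniformly along a convergent sequence of curves. The next lemma extracts the uniformity from the statement of Theorem \ref{klo}, using two elementary facts.

First, if $D\nu$ is the image of $\nu$ under an invertible linear map $D$, then
\begin{equation}\label{linear}
\|D\nu\|_*\lesssim\max(1,\|D^{-1}\|)^{1/p'}\|\nu\|_*.
\end{equation}
This follows by interpolating the action of $D$ on $L^p$ and on $L^p_1$. Second, if $g$ is supported in a fixed bounded interval, then
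\begin{equation}\label{cutoff}
\|g(x_1)\nu\|_*\lesssim\|g\|_{C^3}\|\nu\|_*.
\end{equation}
To see this, write $g$ as a Fourier integral, and note that multiplication by $e^{i\zeta x_1}$ has norm $O(1+|\zeta|)$ on $L^p_{1/p'}$.

\begin{lemma}\label{uniform}
Let $p'>2(d-1)$, and let $a_1,\dots,a_d$ be distinct positive integers. Suppose that $\gamma_n(t)\to(t^{a_1},\dots,t^{a_d})$ in $C^\infty([\frac14,4])$, and that the smooth functions $\chi_n$ are supported in $[\frac12,2]$ and bounded in $C^3$. Then $\limsup_n\|\gamma_n[\chi_n]\|_*<\infty$.
\end{lemma}

\begin{proof}
For large $n$ we may use the first coordinate as the parameter. The curves are then graphs over $x_1=t$ on a fixed compact interval $I\subset(0,\infty)$, and they converge in $C^\infty(I)$ to
\[
\gamma_\infty(t)=(t,t^{c_2},\dots,t^{c_d}),\qquad c_i=a_i/a_1.
\]
By \eqref{cutoff} we may replace the densities by a single smooth $\chi$ supported in the interior of $I$. A Vandermonde computation shows that $\gamma_\infty$ satisfies the determinant condition of Theorem \ref{klo} for $t>0$. It is also homogeneous: $\gamma_\infty(t)=D_c\gamma_\infty(t/c)$, where $D_c=\diag(c,c^{c_2},\dots,c^{c_d})$.

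Suppose that $\limsup_n\|\gamma_n[\chi]\|_*=\infty$. We will glue arcs of the $\gamma_n$ into one curve that violates Theorem \ref{klo}. For large $l$ let $I_l=[1+4^{-l},1+2\cdot4^{-l}]$, and let $\zeta_l$ be a smooth function supported in $I_l$ and equal to $1$ on its middle third.

Fix $l$. Split $\chi$ into finitely many smooth pieces, with supports so short that each is carried into the middle third of $I_l$ by some dilation $t\mapsto ct$ with $c^{-1}I_l\subset I$. For one piece $\chi'$ we have $\limsup_n\|\gamma_n[\chi']\|_*=\infty$. With the corresponding $c$, put
\[
\theta_l(t):=\chi'(t/c),\qquad\gamma_{n,l}(t):=D_c\gamma_n(t/c).
\]
Then $\gamma_{n,l}\to\gamma_\infty$ in $C^\infty(I_l)$ as $n\to\infty$, and $\limsup_n\|\gamma_{n,l}[\theta_l]\|_*=\infty$ by \eqref{linear}. Given $\delta>0$, we can therefore choose $n=n(l)$ so that
\[
\|\zeta_l\,(\gamma_{n(l),l}-\gamma_\infty)\|_{C^{l+d}}\le\delta2^{-l}\qquad\text{and}\qquad\|\gamma_{n(l),l}[\theta_l]\|_*\ge l\,\|\theta_l\|_{C^3}>0.
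\]

The curve
\[
\Gamma:=\gamma_\infty+\sum_l\zeta_l\,(\gamma_{n(l),l}-\gamma_\infty)
\]
is a smooth graph over $x_1$. If $\delta$ is small, it satisfies the determinant condition on $[\frac12,3]$. Thus $\|\Gamma[\chi_0]\|_*<\infty$ for a cutoff $\chi_0$ equal to $1$ on $[1,2]$. But
\[
\gamma_{n(l),l}[\theta_l]=\theta_l(x_1)\,\Gamma[\chi_0],
\]
and for large $l$ this contradicts \eqref{cutoff}.
\end{proof}

We now prove part (a). After a linear change of coordinates, the $i$th component of $\gamma$ is $t^{a_i}+O(t^{a_i+1})$, where $1\le a_1<\dots<a_d$. Take $A=\diag(2^{a_1},\dots,2^{a_d})$. As $j\to-\infty$,
\[
\gamma_j(t):=A^{-j}\gamma(2^jt)\longrightarrow(t^{a_1},\dots,t^{a_d})\qquad\text{in }C^\infty([-4,4]).
\]
Let $\psi\ge0$ be smooth, even and supported in $\{\frac12\le|t|\le2\}$, with $\sum_j\psi(2^{-j}t)=1$ for $t\ne0$. Put
\[
\nu_j:=\gamma_j[\psi(t)/t],\qquad\nu_j^+:=\gamma_j[\psi(t)/|t|],
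\]
and note that $\nu_j$ has mean zero. Apply Lemma \ref{uniform} with $p'=2d-1$, once for $t>0$ and once, after reflecting some coordinates, for $t<0$. It shows that both sequences satisfy the hypotheses of Theorem \ref{criterion}, with $s=1$, for all $j$ below some $j_0$.

Let $T^\sharp$ be formed from $\{\nu_j\}_{j\le j_0}$, and $T^*$ from $\{\nu_j^+\}_{j\le j_0}$. The dilate of $\nu_j$ is $\gamma[\psi(2^{-j}t)/t]$, and similarly for $\nu_j^+$. Consequently
\[
M_\gamma[f]+H_\gamma^\sharp[f]\lesssim T^\sharp[f]+T^*[|f|]+\omega*|f|,
\]
where $\omega$ is a finite positive measure which accounts for $2^{j_0-1}\le|t|\le1$. The last term is bounded on $L^1$, so Theorem \ref{criterion} applies.

If $\gamma$ is a polynomial, its components are linearly independent and have no constant term. Another linear change of coordinates makes them monic with distinct degrees $a_i$. With the corresponding $A$, the curves $\gamma_j$ converge to a monomial curve as $j\to+\infty$, and the same argument handles large $|t|$. The intermediate values of $t$ again contribute a finite measure.

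For part (b) it is enough to show that $\|\gamma[\chi]\|_*<\infty$ for some $p>1$. By compactness there is an $N$ such that $\gamma'(t),\dots,\gamma^{(N)}(t)$ span $\rea^d$ at every point of $\supp\chi$. Fix $p'>\max(N,2(d-1))$. By a partition of unity we may assume that $\chi$ is supported in a small neighborhood of one point, which we translate to $t=0$, $\gamma(0)=0$.

Choose coordinates as in part (a), so that $a_d\le N$, and let $D=\diag(2^{a_1},\dots,2^{a_d})$ and $\gamma_j(t)=D^{-j}\gamma(2^jt)$. Then
\[
\gamma[\chi]=\sum_{j\le j_0}2^j\,D^j\big(\gamma_j[\psi(t)\chi(2^jt)]\big).
\]
By Lemma \ref{uniform} and \eqref{linear}, the $j$th term has norm $O(2^{j(1-N/p')})$, provided the neighborhood is small enough. The series converges, which completes the proof.

\section{Proof of Theorem \ref{cylinder}}

Van der Corput's lemma gives $|\hat\nu_j(\xi)|\lesssim|\xi|^{-1/2}$, which is \eqref{smoothing} with $p=2$ and $s=1$. The weak type $L\log L$ bound follows from the last paragraph of Section \ref{main}.

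For the lower bound we use the familiar fact that a grid has small projections in rational directions. For $i\ge0$,
\[
\mu_{-i}*f(x,y,z)=4^i\iint f(x-u,\,y-t,\,z-4^{-i}u-2^{-i}t^2)\,\chi(2^iu,2^it)\,du\,dt.
\]
Let $J\ge3$, $n=4^J$, $\delta=n^{-2}$ and $\rho=n^{-4}$. Let $F$ be the disjoint union of the boxes
\[
(\delta v,0,\delta w)+[-\rho,\rho]^2\times[-4\rho,4\rho],\qquad v,w\in\{0,\dots,n-1\},
\]
so that $|F|=32n^2\rho^3$.

Fix $1\le i\le J$ and an integer $l$ with $0\le l\le(4^i-1)n$. There are exactly $4^{-i}n$ pairs $(v,w)$ with $4^iw-v=l$, one for each $v\equiv-l\pmod{4^i}$. Define
\[
G_{i,l}:=\Big\{(x,y,z):\ \tfrac54\le2^ix\le\tfrac74,\ \ |2^iy|\le\tfrac12,\ \ \big|z-4^{-i}x-2^{-i}y^2-4^{-i}\delta l\big|\le\rho\Big\}.
\]
Take $(x,y,z)\in G_{i,l}$ and one of these pairs $(v,w)$. Suppose that $|x-u-\delta v|\le\rho$ and $|y-t|\le\rho$. Then $(2^iu,2^it)\in[1,2]\times[-1,1]$, and
\[
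|z-4^{-i}u-2^{-i}t^2-\delta w|\le\rho+4^{-i}|x-u-\delta v|+2^{-i}|y^2-t^2|\le4\rho.
\]
So the integrand for $f=1_F$ is at least $1$ on a square of area $4\rho^2$ in the $(u,t)$ plane. Different pairs give disjoint squares, and hence
\[
\mu_{-i}*1_F\ge4^i\cdot4^{-i}n\cdot4\rho^2=4n\rho^2\qquad\text{on }G_{i,l}.
\]

The sets $G_{i,l}$ are pairwise disjoint. For different $i$ their $x$-ranges are disjoint, and for fixed $i$ we have $4^{-i}\delta\ge n^{-3}>2\rho$. Each has measure $4^{-i}\rho$, and for each $i$ there are at least $4^in/2$ of them. With $\lambda=n\rho^2=n^{-7}$, we conclude that
\[
|\{T^*[1_F]>\lambda\}|\ge\frac{Jn\rho}{2}=\frac J{64}\cdot\frac{|F|}{\lambda}.
\]
Thus \eqref{weak} forces $\Phi(4^{7J})\gtrsim J$ for every $J\ge3$. Since $\Phi$ is nondecreasing, $\Phi(t)\gtrsim\log t$ for large $t$.

\end{document}
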